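\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks]{hyperref}

\counterwithin{section}{part}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\sC}{\mathscr C}
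\newcommand{\bk}{\mathbf k}
\newcommand{\bj}{\mathbf j}
\newcommand{\bu}{\mathbf u}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\tr}{tr}

\title[Betti bounds via rank one matrices]{Betti bounds for spaces of curves via rank one matrices and Manin's conjecture for split quartic del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Feng and Hase-Liu that the space of degree $e$ morphisms from a curve to a projective variety has total compactly supported Betti number at most $K^e$. An affine bundle over this space is open and closed in one explicit variety of rank one matrices, to which a Katz-type estimate applies directly. Neither Jacobians nor moduli of curves are used, and $K$ is explicit and independent of the genus.

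We also give an elementary proof of their arithmetic application, a version of Manin's conjecture for split quartic del Pezzo surfaces over function fields. It works for every finite field of constants and on the entire nef cone.
\end{abstract}
\maketitle

\part*{Introduction}

Cohomological methods for counting curves on a variety over a finite field usually determine the cohomology of the moduli space only in high degrees. To discard the other groups, one needs their total dimension to grow at most exponentially with the degree of the curves. Sawin and Shusterman proved this for rational curves \cite[Theorem B.1]{DLTT25}, and Feng and Hase-Liu proved it in every genus \cite[Theorem A]{FHL26}. Both proofs end with Katz's estimate \cite{Kat01} for affine varieties, so the problem is to describe the moduli space by equations of bounded degree in linearly many variables.

In positive genus the line bundle $f^*\cO(1)$ varies with the morphism $f$. Feng and Hase-Liu keep track of it on the Jacobian. This requires uniform regularity bounds for pushforwards of the Poincar\'e bundle, two stratifications, moduli of curves with level structure, and an ineffective Noetherian induction. We use coordinates in which this line bundle does not appear, and all of these steps become unnecessary.

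For a curve $C$ and a closed subscheme $X\subseteq\PP^n$ over a field $k$, let $\Mor_e(C,X)$ be the scheme of morphisms $f\colon C\to X$ with $\deg f^*\cO(1)=e$. Put $b_c(Y)\coloneqq\sum_i\dim H^i_c(Y_{\bar k},\Ql)$, where $\ell$ is any prime invertible in $k$.

\begin{maintheorem}[Uniform Betti bounds]\label{thm:main}
Let $n\ge1$ and $\delta\ge2$. Let $C$ be a smooth projective geometrically connected curve of genus $g$ over a field $k$, and let $X\subseteq\PP^n_k$ be a closed subscheme cut out set-theoretically by forms of degree at most $\delta$. Then for every $e\ge0$,
\[
b_c\bigl(\Mor_e(C,X)\bigr)\le 3\,(24\delta+12)^{2(n+1)^2(2e+g+1)}.
\]
In particular, $b_c(\Mor_e(C,X))\le K^e$ for all $e\ge\max(1,2g-1)$, with $K=3(24\delta+12)^{8(n+1)^2}$.
\end{maintheorem}

For equations of degrees $d_1,\dots,d_s$, the choice $\delta=\max(2,d_1,\dots,d_s)$ gives \cite[Theorem A]{FHL26}, with a constant that depends on neither $g$ nor $s$.

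The proof adapts Jouanolou's device \cite{Jou73}: the square matrices of rank one and trace one form an affine variety that is an affine bundle over $\PP^n$. The plan of passing to an affine bundle of solutions of a B\'ezout equation and then applying Katz's estimate comes from \cite{DLTT25,FHL26}. Perrin and Pasquier--Perrin \cite[\S1.2]{PP11} used affine bundles over a target to obtain affine bundles over its morphism spaces. What we add is a twisted, doubled form of the device, in which the degree of the morphism is locally constant and so requires no equations.

\section*{Manin's conjecture}

Let $B$ be a smooth projective geometrically connected curve of genus $g$ over $\Fq$. Let $S$ be a smooth quartic del Pezzo surface over $\Fq$ that is split, that is, of Picard rank $6$. For $\alpha\in N_1(S)_\ZZ$, write $h(\alpha)=-K_S\cdot\alpha$, and let $M_\alpha$ be the space of morphisms $B\to S$ of class $\alpha$. For a finite union $\sC\subseteq\Nef_1(S)$ of rational polyhedral cones, put
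\[
N^{\sC}(d)\coloneqq\sum_{\substack{\alpha\in\sC\cap N_1(S)_\ZZ\\ h(\alpha)\le d}}\#M_\alpha(\Fq),
\qquad
\alpha(-K_S,\sC)\coloneqq6\operatorname{Vol}\bigl(\sC\cap\{h\le1\}\bigr),
\]
where $N_1(S)_\ZZ$ has covolume one.

Feng and Hase-Liu insert their Betti bound into the homological sieve of \cite{DLTT25} to find the asymptotics of $N^\sC(d)$ for $\sC=\{l\ge\varepsilon h\}$. Here $l$ is a suitable rational piecewise linear function, $\varepsilon>0$ is small and rational, and $q^\varepsilon$ must exceed a constant depending on $g$ \cite[Theorem B]{FHL26}. Theorem \ref{thm:main} can be used in that argument unchanged. There is, however, also a direct proof, which gives more.

\begin{maintheorem}\label{thm:manin}
For every $q$, $B$, $S$ as above and every $\sC$ with nonempty interior,
\[
N^{\sC}(d)\sim(1-q^{-1})^{-1}\alpha(-K_S,\sC)\,\beta(S)\,\tau_{-K_S}(S)\,q^dd^5\qquad(d\to\infty),
\]
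where the constants of Peyre are $\beta(S)=1$ and
\[
\tau_{-K_S}(S)=q^{2-8g}(1-q^{-1})^{-6}\bigl(\#\Jac(B)(\Fq)\bigr)^6\prod_{c\in|B|}(1-q^{-|c|})^6\,\frac{\#S(\mathbb F_{q^{|c|}})}{q^{2|c|}}.
\]
\end{maintheorem}

This contains \cite[Theorem B]{FHL26}. For $\sC=\Nef_1(S)$ it counts all morphisms whose image is not one of the sixteen lines, and so proves Manin's conjecture for $S$ over $\Fq(B)$.

\subsection*{Related work}
Das--Lehmann--Tanimoto--Tosteson \cite{DLTT25} treated $B=\PP^1$ for large $q$ and a shrunken cone. From them we take the contraction to $\PP^1\times\PP^1$ adapted to $\alpha$, the resulting upper bound, and the evaluation of the main term by a virtual height zeta function. The rank two bundles of Section \ref{sec:line} appear in \cite{FHL26}, and Lemma \ref{lem:upper}(i) is a variant of a lemma attributed there to Tanimoto. Bernert--Faisant--Glas \cite{BFG26} settled split quintic del Pezzo surfaces for all $q$ by showing that certain vector bundles are balanced on average, and Proposition \ref{prop:mean} applies the same principle. For conic fibrations on quartic del Pezzo surfaces over $\mathbb Q$, see \cite{BB11,BS19}. The Betti bound is also an input to Tanimoto's work on nonconstant fibrations \cite{Tan26}, which Theorem \ref{thm:manin} does not cover.

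\subsection*{Conventions}
Points of $\PP^n$ are lines, so that $\cO(-1)\subset\cO^{\oplus(n+1)}$. The two parts are independent of each other, and neither relies on a result of \cite{FHL26} or \cite{DLTT25}.

\part{Betti bounds for spaces of curves}

Since $b_c$ is computed over $\bar k$, we assume in this part that $k$ is algebraically closed.

\section{Outline of the proof}

We fix one line bundle $L$ on $C$ and consider rank one matrices with entries in $H^0(C,L)$. A matrix of this kind that vanishes nowhere defines a morphism $C\to\PP^n$, namely its column space. We force nonvanishing by linear equations: the matrix has two square blocks, and their traces are prescribed sections with no common zero. The morphism then has locally constant degree, so the degree $e$ locus contributes a direct summand to the cohomology of the matrix variety. The Euler sequence shows that this locus is an affine bundle over $\Mor_e(C,\PP^n)$.

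\section{Preliminaries}

We use Katz's bound in the following form, due to Wan and Zhang, in which the number of equations plays no role.

\begin{theorem}[{\cite[\S1.1]{WZ25}}]\label{thm:katz}
If $Y\subseteq\Aff^N_k$ is the zero locus of a set of polynomials of degree at most $\delta$, then $b_c(Y)\le3(24\delta+12)^N$.
\end{theorem}

\begin{lemma}\label{lem:torsor}
Let $Y$ be separated of finite type over $k$, and let $\pi\colon Y'\to Y$ be a torsor under a vector bundle of rank $r$. Then $b_c(Y')=b_c(Y)$.
\end{lemma}

\begin{proof}
The trace map $R\pi_!\Ql\to\Ql(-r)[-2r]$ is an isomorphism, since by proper base change this can be checked on the geometric fibres, which are copies of $\Aff^r$.
\end{proof}

\section{A matrix model for the morphism space}

Choose a line bundle $L$ on $C$ of degree $2e+2g$. It is globally generated, so it has two sections $\sigma_1,\sigma_2$ with no common zero. The space $V\coloneqq H^0(C,L)$ has dimension $2e+g+1$. Hence the pairs $(P_1,P_2)$ of $(n+1)\times(n+1)$ matrices with entries in $V$ form an affine space $\Aff^N$ with
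\[
N=2(n+1)^2(2e+g+1).
\]
We regard such a pair as one matrix $P=(P_1\,|\,P_2)$ with $n+1$ rows.

\begin{definition}
Let $W\subseteq\Aff^N$ be the closed subscheme on which
\[
\tr P_1=\sigma_1,\qquad\tr P_2=\sigma_2,\qquad\text{all $2\times2$ minors of $P$ vanish in }H^0(C,L^{\otimes2}).
\]
\end{definition}

In bases of $V$ and $H^0(C,L^{\otimes2})$, these equations have degree at most $2$.

\begin{prop}\label{prop:model}
Taking the column space defines a morphism $\pi\colon W\to\Mor(C,\PP^n)$. The preimage $W_e$ of $M\coloneqq\Mor_e(C,\PP^n)$ is open and closed in $W$, and $W_e\to M$ is a torsor under a vector bundle of constant rank.
\end{prop}

\begin{proof}
A $T$-point of $W$ is a map $P\colon(L^{-1})^{\oplus(2n+2)}\to\cO^{\oplus(n+1)}$ on $C\times T$ with the prescribed traces and with vanishing $2\times2$ minors. Since $\sigma_1,\sigma_2$ have no common zero, near each point of $C\times T$ some entry of $P$ is invertible. The minors then show that every column is a multiple of the column containing that entry. So the image of $P$ is a line subbundle of $\cO^{\oplus(n+1)}$, and it equals $f^*\cO(-1)$ for a unique $f\colon C\times T\to\PP^n$. This construction commutes with base change and defines $\pi$. The degree of a line bundle is locally constant in families, so $W_e$ is open and closed.

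Next, view $\cO(-1)^{\oplus(n+1)}$ as the bundle on $\PP^n$ of square matrices whose columns lie in the tautological line. The matrix with columns $h_0x,\dots,h_nx$ has trace $\sum h_ix_i$, so the Euler sequence reads
\begin{equation}\label{eq:euler}
0\longrightarrow\Omega_{\PP^n}\longrightarrow\cO(-1)^{\oplus(n+1)}\xrightarrow{\ \tr\ }\cO\longrightarrow0.
\end{equation}
The $T$-points of $W$ above a given $f\colon C\times T\to\PP^n$ are exactly the pairs of sections of $L\otimes f^*\cO(-1)^{\oplus(n+1)}$ with traces $\sigma_1,\sigma_2$. Indeed, the minors of such a pair vanish, and its columns generate all of $f^*\cO(-1)$ because locally some entry is invertible.

Pull back \eqref{eq:euler} along the universal morphism $C\times M\to\PP^n$ and tensor with $L$. We claim that all three terms have vanishing $H^1$ on the fibre over each $f\in M$. The sheaf $\Omega_{\PP^n}(2)$ is generated by the sections $x_i\,dx_j-x_j\,dx_i$. Hence $L\otimes f^*\Omega_{\PP^n}$ is a quotient of a sum of copies of $L\otimes f^*\cO(-2)$, which has degree $2g$. The other two terms are sums of line bundles of degree at least $2g$. As $H^1$ is right exact on a curve, the claim follows.

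By cohomology and base change \cite[III.12.11]{Har77}, pushing forward to $M$ gives an exact sequence of vector bundles of constant ranks
\[
0\longrightarrow\cK\longrightarrow\cE\xrightarrow{\ \tr\ }V\otimes\cO_M\longrightarrow0,
\]
whose formation commutes with base change. By the description of $T$-points above, $W_e$ is the preimage of the constant section $(\sigma_1,\sigma_2)$ in the total space of $\cE^{\oplus2}$. This is a torsor under $\cK^{\oplus2}$.
\end{proof}

\section{Putting everything together}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ be cut out set-theoretically by forms $F_i$ of degrees $d_i\le\delta$. Define a closed subscheme $W^X\subseteq W$ by requiring
\[
F_i(v)=0\ \text{ in }H^0(C,L^{\otimes d_i})\qquad\text{for every $i$ and every column $v$ of $P$}.
\]
Then $W^X$ is defined in $\Aff^N$ by equations of degree at most $\delta$.

Let $P\in W(k)$ and $f=\pi(P)$. At each point $c\in C(k)$, all columns of $P$ lie on the line $f(c)$, and one of them spans it. Since $C$ is reduced, $P$ lies in $W^X$ if and only if $f$ factors through $X$. Thus the closed subschemes $W^X\cap W_e$ and $\pi^{-1}(\Mor_e(C,X))$ of $W_e$ have the same reduction, and hence the same cohomology. We obtain
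\[
b_c\bigl(\Mor_e(C,X)\bigr)=b_c(W^X\cap W_e)\le b_c(W^X)\le3(24\delta+12)^N.
\]
The equality follows from Proposition \ref{prop:model} and Lemma \ref{lem:torsor}. The first inequality holds because $W^X\cap W_e$ is open and closed in $W^X$, and the second is Theorem \ref{thm:katz}.

Finally, $e\ge\max(1,2g-1)$ implies $2e+g+1\le4e$, which gives the bound $K^e$.
\end{proof}

\begin{remark}
The refinement of Wan and Zhang is only a convenience. Each condition defining $W^X$ takes values in some $H^0(C,L^{\otimes j})$ with $j\le\delta$, and the number of conditions depends only on $n$ and the number $s$ of forms. So $W^X$ has $r=O_{n,s,\delta}(e+g+1)$ equations. Katz's bound $3(\delta+2)^{N+r}$, the input used in \cite{FHL26}, therefore also gives the bound $K^e$, with $K=K(n,s,\delta)$.
\end{remark}

\part{Manin's conjecture for split quartic del Pezzo surfaces}

In this part all divisors and morphisms are defined over $\Fq$. Implied constants may depend on $q$, $B$ and $S$. We write $q^{o(n)}$ for a quantity that is $O_\eta(q^{\eta n})$ for every $\eta>0$.

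\section{Outline of the proof}

A morphism to $S$ is a pair of morphisms to $\PP^1$, and its class records their degrees and the lengths of the intersections of four pairs of fibres. M\"obius inversion reduces the problem to counting morphisms to $\PP^1$ with four fibres containing given divisors. These correspond to sections of rank two bundles, which Riemann--Roch counts unless a bundle is very unstable. In that case a destabilizing subsheaf determines the divisors up to $q^{o(h)}$ choices, so such divisors are rare. An upper bound of the right order handles the classes near a finite set of walls.

\section{Preliminaries}

\subsection{Divisors on the curve}
Write $|D|$ for the degree of a divisor, $\mu$ for the M\"obius function on effective divisors, and $x_c=q^{-|c|}$ for a closed point $c\in B$. Each $\Pic^n(B)$ has $J\coloneqq\#\Jac(B)(\Fq)$ elements. By Riemann--Roch,
\begin{equation}\label{eq:divisors}
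\#\{D\ge0:|D|=n\}=\kappa q^n+O(1),\qquad\kappa\coloneqq\frac{Jq^{1-g}}{q-1}.
\end{equation}
We also use the \emph{divisor bound}: an effective divisor $\sum m_cc$ of degree $n$ has $q^{o(n)}$ effective subdivisors. Indeed, $(m_c+1)q^{-\eta m_c|c|}$ is at most $1$ if $q^{\eta|c|}\ge2$, and is bounded for the finitely many other $c$.

A \emph{configuration} is a quadruple $U=(U_1,\dots,U_4)$ of effective divisors with pairwise disjoint supports. Put $\deg U=(|U_1|,\dots,|U_4|)$, $|U|=\sum|U_i|$ and $\mu(U)=\prod\mu(U_i)$. Quadruples are ordered componentwise, and $|\bu|=\sum u_i$ for $\bu\in\ZZ_{\ge0}^4$.

\subsection{Quartic del Pezzo surfaces}\label{subsec:dP}
Since $S$ is split, its lines are defined over $\Fq$, and it is the blow-up of $\PP^2$ in five rational points. In particular, the expression for $\tau_{-K_S}(S)$ in Theorem \ref{thm:manin} equals
\begin{equation}\label{eq:tau}
\tau\coloneqq q^{2-2g}\kappa^6\prod_c(1-x_c)^6(1+6x_c+x_c^2).
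\end{equation}

For $j=1,2$, the lines through the $j$th point and the conics through the other four points give two fibrations $S\to\PP^1$, with fibre classes $\Phi_j$ and $-K_S-\Phi_j$. Let $\alpha\ne0$ be a nef integral class and put $h=h(\alpha)$. Choose $F\in\{\Phi_1,-K_S-\Phi_1\}$ and $F'\in\{\Phi_2,-K_S-\Phi_2\}$ so that
\[
a\coloneqq F\cdot\alpha\le h/2,\qquad a'\coloneqq F'\cdot\alpha\le h/2.
\]
In all four cases $F\cdot F'=1$, so the two fibrations define a birational morphism $S\to\PP^1\times\PP^1$. We have $K_S^2=4$, and $S$ has no curve of self-intersection less than $-1$. Hence this morphism is the blow-up of four points $(p_i,p_i')$, with the $p_i$ distinct and the $p_i'$ distinct. These points are rational, since the exceptional curves $E_i$ are lines. Put $k_i=E_i\cdot\alpha$ and $\bk=(k_i)$. From $-K_S=2F+2F'-\sum E_i$ we get
\begin{equation}\label{eq:degrees}
h=2a+2a'-|\bk|,\qquad 2a-|\bk|=h-2a'\ge0,\qquad 2a'-|\bk|=h-2a\ge0.
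\end{equation}

Let $w(\alpha)$ be the minimum of the two numbers $|(K_S+2\Phi_j)\cdot\alpha|$ and the sixteen numbers $E\cdot\alpha$, where $E$ is a line. Since $F-E_i$ and $F'-E_i$ are classes of lines,
\begin{equation}\label{eq:walls}
2a-|\bk|,\quad2a'-|\bk|,\quad k_i,\quad a-k_i,\quad a'-k_i\quad\text{are all at least }w(\alpha).
\end{equation}

\section{Morphisms to the line with prescribed incidences}\label{sec:line}

Fix $a\ge0$ and distinct points $p_1,\dots,p_4\in\PP^1(\Fq)$, cut out by linear forms $\lambda_1,\dots,\lambda_4$. For a configuration $U$, let $A(U)$ be the number of morphisms $f\colon B\to\PP^1$ of degree $a$ with $U_i\subseteq f^{-1}(p_i)$ as schemes for all $i$. We compare it with
\[
\widehat A(U)\coloneqq\gamma\,\theta(U)\,q^{2a-|U|},\qquad
\gamma\coloneqq q^{1-g}\kappa\prod_c(1-x_c^2),\qquad
\theta(U)\coloneqq\prod_{c\in\Supp U}(1+x_c)^{-1}.
\]
For $L\in\Pic^a(B)$, the sheaf
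\[
\cF_{U,L}\coloneqq\ker\Bigl(L^{\oplus2}\xrightarrow{(\lambda_i)}\bigoplus_iL|_{U_i}\Bigr)
\]
is a rank two bundle of degree $\Delta\coloneqq2a-|U|$. The number $(q-1)A(U)$ counts the pairs $(L,s)$ for which $s\in H^0(\cF_{U,L})$ has no zero as a section of $L^{\oplus2}$.

\begin{lemma}\label{lem:upper}
\textup{(i)} We have $A(U)\ll q^{\max(\Delta,0)}$.

\textup{(ii)} If $a\ge1$, then $\sum_UA(U)\ll q^{2a+o(a)}$, where $U$ runs over all configurations.
\end{lemma}

\begin{proof}
A section without zeros exhibits $\cF_{U,L}$ as an extension of a line bundle of degree $\Delta$ by $\cO_B$. Then $h^0(\cF_{U,L})\le2+\max(\Delta,0)$, which proves (i). Taking $U=0$, we see that there are $O(q^{2a})$ morphisms $f$ of degree $a$. The divisor bound for the divisors $f^*p_i$ now gives (ii).
\end{proof}

\begin{lemma}\label{lem:balanced}
Let $\nu$ be a real number with $0\le\Delta/2\le\nu\le\Delta$. Suppose that for no $L\in\Pic^a(B)$ does $\cF_{U,L}$ have an invertible subsheaf of degree greater than $\nu$. Then $|A(U)-\widehat A(U)|\ll q^{\nu+o(a)}$.
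\end{lemma}

\begin{proof}
For a reduced effective divisor $D$, put $\cG_{D,L}=\cF_{U,L}\cap L(-D)^{\oplus2}$. Write $D=D_1+D_2$, with $D_1$ supported on $\Supp U$ and $D_2$ disjoint from it. At a point of $U_i$ the coordinate $\lambda_i(s)$ already vanishes, so
\[
\deg\cG_{D,L}=\Delta-|D_1|-2|D_2|,\qquad\cG_{D,L}\subseteq\cF_{U,L}(-D_2).
\]
M\"obius inversion gives the first of the following identities, and Riemann--Roch with an Euler product expansion gives the second:
\[
(q-1)A(U)=\sum_{L,D}\mu(D)\bigl(q^{h^0(\cG_{D,L})}-1\bigr),\qquad
(q-1)\widehat A(U)=\sum_{L,D}\mu(D)\,q^{\chi(\cG_{D,L})}.
\]

We compare the sums term by term. If $|D_2|>\nu$, then $h^0(\cG_{D,L})=0$ by hypothesis, and the terms differ by $O(q^{\Delta-2|D_2|})$. If $|D_2|\le\nu$, they differ by $O(q^{\nu-|D_2|})$. This is clear when $h^1(\cG_{D,L})=0$. Otherwise Serre duality gives a nonzero map $\cG_{D,L}\to\omega_B$. Its kernel is invertible of degree at most $\nu-|D_2|$, so
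\[
\chi(\cG_{D,L})\le h^0(\cG_{D,L})\le g+1+\nu-|D_2|.
\]
As $|U|\le2a$, there are $q^{o(a)}$ choices of $D_1$. By \eqref{eq:divisors}, the total difference is therefore
\[
\ll q^{o(a)}\Bigl(\sum_{0\le j\le\nu}q^\nu+\sum_{j>\nu}q^{\Delta-j}\Bigr)\ll q^{\nu+o(a)}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:mean}
Let $\bu\in\ZZ_{\ge0}^4$ and a real number $r\ge0$ satisfy $2a-|\bu|\ge3r$ and $a-u_i\ge r$ for all $i$. Then
\[
\sum_{\deg U=\bu}|A(U)-\widehat A(U)|\ll q^{2a-r+o(a)}.
\]
\end{prop}

\begin{proof}
Put $\Delta=2a-|\bu|$ and $\nu=\Delta-r$. There are $O(q^{|\bu|})$ configurations of degree $\bu$, so those satisfying the hypothesis of Lemma \ref{lem:balanced} contribute $O(q^{2a-r+o(a)})$.

For any other $U$, there is an invertible subsheaf $\mathcal N\subset\cF_{U,L}$ of degree greater than $\nu$. Then $L'=L\otimes\mathcal N^{-1}$ has degree less than $a-\nu$, and we obtain a nonzero $s\in H^0(L')^{\oplus2}$ such that each $\lambda_i(s)$ vanishes on $U_i$. No $\lambda_i(s)$ is identically zero. Otherwise the three sections $\lambda_j(s)$ with $j\ne i$ would be nonzero and proportional, and we would have
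\[
\deg L'\ge|\bu|-u_i=(a-\Delta)+(a-u_i)\ge a-\nu.
\]
So by the divisor bound each pair $(L',s)$ arises from $q^{o(a)}$ configurations. Since $1\le h^0(L')\le\deg L'+1$, there are $O(q^{2(a-\nu)})$ pairs. Each configuration contributes $O(q^\Delta)$ by Lemma \ref{lem:upper}(i). This suffices, because $2(a-\nu)+\Delta=2a-\Delta+2r\le2a-r$.
\end{proof}

\section{Manin's conjecture for curves of any genus}

\subsection{The height zeta function}
Define
\[
Z(t)=\sum_{\bk}z_\bk t^\bk\coloneqq\sum_{T\le U}\mu(U-T)\,\theta(U)^2\,q^{|T|-2|U|}\,t^{\deg T},
\]
where $T$ and $U$ are configurations and $t=(t_1,\dots,t_4)$. By \eqref{eq:divisors}, the sum converges absolutely when all $|t_i|<1$.

\begin{lemma}\label{lem:zeta}
We have $\gamma^2z_\bk=\tau+O(q^{-\min_ik_i/4})$.
\end{lemma}

\begin{proof}
At a closed point $c$, write $x=x_c$ and $y_i=xt_i^{|c|}$. The point lies in at most one $U_i$. If its multiplicity there is $m\ge1$, then only the multiplicities $m$ and $m-1$ in $T_i$ contribute, and together they give $(1+x)^{-2}(y_i^m-x^2y_i^{m-1})$. Thus $Z=\prod_cZ_c$, where
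\[
Z_c=1+\frac1{(1+x)^2}\sum_{i=1}^4\frac{y_i-x^2}{1-y_i},\qquad Z_c(1,1,1,1)=\frac{1+6x+x^2}{(1+x)^2}.
\]
The product $H_c\coloneqq Z_c\prod_i(1-y_i)$ is a polynomial of degree at most $4$ in the $y_i$ with bounded coefficients. Its constant term is $1+O(x^2)$ and its linear coefficients are $O(x)$. For $|t_i|\le q^{1/4}$ we have $|y_i|\le x^{3/4}$, so every term of $H_c-1$ is $O(x^{3/2})$. Since $\sum_cx_c^{3/2}<\infty$, the series $H\coloneqq\prod_cH_c=\sum_\bj\xi_\bj t^\bj$ satisfies $\sum_\bj|\xi_\bj|q^{|\bj|/4}<\infty$.

Now $Z=H\prod_i\sum_nb_nt_i^n$, where $q^nb_n$ is the number of effective divisors of degree $n$. By \eqref{eq:divisors}, the $b_n$ are bounded and $b_n=\kappa+O(q^{-n/4})$; this also holds for $n<0$, where $b_n=0$. Hence
\[
z_\bk=\sum_\bj\xi_\bj\prod_ib_{k_i-j_i}=\kappa^4H(1,1,1,1)+O(q^{-\min_ik_i/4}).
\]
Comparing Euler factors with \eqref{eq:tau} gives $\gamma^2\kappa^4H(1,1,1,1)=\tau$.
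\end{proof}

\subsection{Proof of the main results}

\begin{theorem}\label{thm:class}
For every nonzero nef integral class $\alpha$, with $h=h(\alpha)$,
\[
\#M_\alpha(\Fq)\ll q^h\qquad\text{and}\qquad\#M_\alpha(\Fq)=\tau q^h+O\bigl(q^{h-w(\alpha)/4+o(h)}\bigr).
\]
\end{theorem}

\begin{proof}
Use the notation of Section \ref{subsec:dP}. Let $A,\widehat A$ be the functions attached to $a$ and the $p_i$, and $A',\widehat A'$ those attached to $a'$ and the $p_i'$. As $h>0$, we have $(a,a')\ne(0,0)$. So every pair $(f,f')$ of morphisms $B\to\PP^1$ of degrees $(a,a')$ lifts uniquely to $S$. The lift pulls $E_i$ back to $G_i\coloneqq f^{-1}(p_i)\cap f'^{-1}(p_i')$, and it has class $\alpha$ exactly when the configuration $G$ has degree $\bk$. All morphisms of class $\alpha$ arise in this way. By Lemma \ref{lem:upper}(i) and \eqref{eq:degrees},
\[
\#M_\alpha(\Fq)\le\sum_{\deg T=\bk}A(T)A'(T)\ll q^{|\bk|}\,q^{2a-|\bk|}\,q^{2a'-|\bk|}=q^h.
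\]

For the second estimate we may now assume $r\coloneqq w(\alpha)/4>0$, so that $a,a'\ge1$. Detecting the condition $G=T$ by M\"obius inversion gives
\begin{equation}\label{eq:sieve}
\#M_\alpha(\Fq)=\sum_{\substack{T\le U\\ \deg T=\bk}}\mu(U-T)\,A(U)A'(U).
\end{equation}
The same sum with $\widehat A\widehat A'$ in place of $AA'$ equals $\gamma^2z_\bk q^h$, which is $\tau q^h+O(q^{h-r})$ by Lemma \ref{lem:zeta} and \eqref{eq:walls}. It remains to show that the two sums differ by $O(q^{h-r+o(h)})$. Note that $r\le h/4$, and that a configuration $U$ with $|U|\le2h$ admits only $q^{o(h)}$ choices of $T$.

First consider the terms with $|U|>|\bk|+r$. If $A(U)\ne0$, then $|U|\le4a\le2h$. Moreover $A'(U)\ll q^{h-2a-r}$ by Lemma \ref{lem:upper}(i), since $2a'-|\bk|=h-2a\ge r$. By Lemma \ref{lem:upper}(ii), these terms contribute $O(q^{h-r+o(h)})$ to \eqref{eq:sieve}. There are $O((j+1)^3q^{|\bk|+j})$ pairs $(T,U)$ with $|U|=|\bk|+j$, so the contribution to the second sum is
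\[
\ll q^h\sum_{j>r}(j+1)^3q^{-j}\ll q^{h-r+o(h)}.
\]

In the other terms, $\bu=\deg U$ satisfies $\bu\ge\bk$ and $|\bu|\le|\bk|+r\le2h$. There are $O(h^4)$ such vectors. By \eqref{eq:walls}, each satisfies the hypotheses of Proposition \ref{prop:mean} for both $a$ and $a'$. By Lemma \ref{lem:upper}(i) and \eqref{eq:degrees},
\[
|AA'-\widehat A\widehat A'|\le A'\,|A-\widehat A|+\widehat A\,|A'-\widehat A'|\ll q^{h-2a}|A-\widehat A|+q^{h-2a'}|A'-\widehat A'|.
\]
Summing with Proposition \ref{prop:mean} again gives $O(q^{h-r+o(h)})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manin}]
The slice $\sC\cap\{h=1\}$ is a finite union of polytopes, and $h\colon N_1(S)_\ZZ\to\ZZ$ is surjective because lines have degree one. Hence $\sC$ contains $\alpha(-K_S,\sC)n^5+O(n^4)$ integral classes with $h=n$.

The eighteen classes defining $w$ have negative square, so none is proportional to $K_S$. Each of the corresponding linear forms therefore takes any given value on $O(n^4)$ nef integral classes with $h=n$. So for $\varepsilon>0$, only $O(\varepsilon n^5+n^4)$ of these classes have $w<\varepsilon n$. Apply the first estimate of Theorem \ref{thm:class} to them, and the second to all the others. This gives
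\[
\frac1{q^nn^5}\sum_{\substack{\alpha\in\sC\cap N_1(S)_\ZZ\\ h(\alpha)=n}}\#M_\alpha(\Fq)=\alpha(-K_S,\sC)\,\tau+O(\varepsilon+n^{-1})+O_\varepsilon(q^{-\varepsilon n/8}).
\]
Since $\varepsilon$ is arbitrary, the left side tends to $\alpha(-K_S,\sC)\tau$. The class $\alpha=0$ contributes $O(1)$ to $N^\sC(d)$, and $\sum_{n\le d}q^nn^5\sim(1-q^{-1})^{-1}q^dd^5$. This proves the asymptotic formula with $\tau$ in place of $\beta(S)\tau_{-K_S}(S)$. The appendix identifies these constants.
\end{proof}

\part*{Appendix: Peyre's constant}

We recall the standard evaluation of the constants of \cite{Pey95,Pey12}, normalized as in \cite{FHL26}. Let $K=\Fq(B)$. The Galois action on $\Pic(S_{\overline K})\cong\ZZ^6$ is trivial. Hence $\beta(S)=\#H^1(K,\ZZ^6)=1$, and the $L$-function of the Picard group is $\zeta_B(s)^6$. Since $S_K$ is rational, the Brauer group imposes no condition on adelic points. The model $S\times B$ is smooth over $B$, so the local volume at $c$ is $\#S(\mathbb F_{q^{|c|}})/q^{2|c|}=1+6x_c+x_c^2$. The definition of the Tamagawa constant therefore reads
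\[
\tau_{-K_S}(S)=q^{2(1-g)}\Bigl(\lim_{s\to1}(1-q^{1-s})\zeta_B(s)\Bigr)^6\prod_c(1-x_c)^6(1+6x_c+x_c^2).
\]
By \eqref{eq:divisors} the limit is $\kappa$, so $\tau_{-K_S}(S)=\tau$.

\end{document}
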